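\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ZN}{\mathbb{Z}_N}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\MD}{\mathcal{D}}

\begin{document}
\title[Entire multivalued minimal graphs via $\ZN$ symmetry]{Existence of non-flat entire multivalued minimal graphs over $\R^4$ via $\ZN$ symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
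\maketitle

\begin{abstract}
Using a cyclic symmetry of large order, we show that Bernstein's theorem fails for multivalued minimal graphs in every dimension $n\ge4$. We construct an entire $C^{1,\alpha}$ multivalued minimal graph over $\R^4$ which has no flat open subset. We also construct a complete non-flat stable minimal hypersurface in $\R^4$, with cubic volume growth, whose only singular points are branch points.
\end{abstract}

\section{Introduction}

\subsection{The multivalued minimal graphs}
A $Q$-valued function on $\R^n$ assigns to each point an unordered $Q$-tuple of real numbers. It is $C^{1,\alpha}$ if it has first order Taylor expansions and the $Q$-tuple of pairs (value, gradient) is locally $\alpha$-H\"older. We call it an \emph{entire minimal graph} if its graph is stationary in $\R^{n+1}$. Such graphs model stable minimal hypersurfaces near branch points. Branched examples over bounded domains were found by Simon and Wickramasekera \cite{SW}, by Krummel \cite{Kr}, and by Franceschini, Mazzeo and Minter \cite{FMM}.

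For $Q=1$, every entire minimal graph is a hyperplane when $n\le7$ \cite{Al,Ss}, and this fails when $n\ge8$ \cite{BDG}. The multivalued Bernstein problem asks whether, for $n\le7$, every entire $Q$-valued minimal graph is a union of hyperplanes. Simons' argument does not apply, because the second fundamental form is in general not $W^{1,2}$ near a branch point. Hiesmayr \cite{Hi} gave a positive answer for $Q=2$ and $n\le3$. To our knowledge, for $4\le n\le 7$ the problem has not been decided for any $Q\ge2$. The goal of this paper is to give a negative answer in all these dimensions, for suitable large $Q$.

\subsection{The expansions near the branch set}
On the $m$-fold cover $z=\zeta^m$ of a disc, a harmonic function has an expansion
$$\Re\sum_{j\ge0}c_jz^{j/m}.$$
The terms with $0<j<m$ have unbounded gradient, and they obstruct the construction of $C^{1,\alpha}$ solutions. He \cite{He} removed this obstruction for $\mathbb Z_2$ harmonic 1-forms, where $m=2$, by imposing a $\mathbb Z_3$ symmetry which fixes the branch set. Symmetry is used in the same way in \cite{SW,Kr,TW,FMM}.

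We apply this idea with $m=N-1$ and the symmetry $\zeta\mapsto e^{2\pi i/N}\zeta$. The case $N=3$ is that of \cite{He}. Only the terms with $N\mid j$ survive, so the symmetry removes the linear term $j=m$ along with the singular ones.

\begin{definition}
Let $N\ge3$ and $m=N-1$, and define $\pi:\C^2\to\C^2=\R^4$ by $\pi(\zeta_1,\zeta_2)=(\zeta_1^m,\zeta_2^m)$. A function $U$ on $\C^2$ is called \emph{$\ZN$ symmetric} if it is unchanged when either $\zeta_j$ is multiplied by $e^{2\pi i/N}$. The associated $m^2$-valued function is $z\mapsto\{U(\zeta):\pi(\zeta)=z\}$.
\end{definition}

Two features of this symmetry drive the construction. First, no nonconstant affine function of $z$ is $\ZN$ symmetric, so any nonconstant symmetric solution is a counterexample. Second, the quotient of the cover is a product of two flat cones of angle $2\pi(N-1)/N$. For large $N$ this space is almost Euclidean, and the classical theory controls its minimal hypersurfaces at every scale.

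\subsection{Main results}
Our main theorem is the following.

\begin{theorem}\label{thm_main}
For every $\epsilon>0$ there is $N_0$ such that, for each $N\ge N_0$, there is a $\ZN$ symmetric function $U$ for which the following hold.
\begin{itemize}
\item[(i)] The associated $(N-1)^2$-valued function is an entire $C^{1,\alpha}$ minimal graph over $\R^4$, for some $\alpha>0$. It is stable, and its sheets are real analytic away from $\{z_1z_2=0\}$.
\item[(ii)] No nonempty open subset of the graph lies in a hyperplane.
\item[(iii)] $|U|\le C(1+|z|)^{1+\epsilon}$.
\end{itemize}
\end{theorem}

Taking products with $\R^{n-4}$, we obtain the following.

\begin{corollary}
For every $n\ge4$ there is an entire $C^{1,\alpha}$ multivalued minimal graph over $\R^n$ which is not a union of hyperplanes.
\end{corollary}

A complete two-sided stable minimal immersion of a 3-manifold in $\R^4$ is flat. This was proved in \cite{SSY} assuming cubic volume growth, and in \cite{CL} in general. Our construction shows that it fails as soon as branch points are allowed.

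\begin{theorem}\label{thm_stable}
There is a proper map from a 3-manifold without boundary to $\R^4$ which defines a non-flat, two-sided, stable minimal hypersurface with cubic volume growth. Near each point, it is either a smooth embedding or a parametrization of a $C^{1,\alpha}$ multivalued graph branched along a curve.
\end{theorem}

There is no such surface with quadratic area growth in $\R^3$, by the logarithmic cut-off argument. Our $N_0$ is not explicit. We do not decide the Bernstein problem for $Q=2$ and $4\le n\le7$, or for $Q\ge3$ and $n=3$.

Several earlier ideas are related to ours. Morgan \cite{Mo} showed that minimizing hypersurfaces can pass through the vertex of a nearly flat cone of dimension at least four; see also \cite{DJX}. Simon \cite{Si} constructed entire graphs as normalized limits of solutions of Dirichlet problems. Lemma \ref{lem_tilt} adapts Bellettini's use of De Giorgi iteration \cite{Be}. We also recall an announcement by Wang and Zhang \cite{WZ} of a non-flat stable branched \emph{cone} in $\R^4$. The vertex of such a cone is a singular point which is not a branch point, whereas our examples have no such points. We do not use that result.

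\section{Flatness and separation}
In this section we study minimizers in smoothings of the quotient cone. All estimates will be independent of the smoothing.

\subsection{The metrics}
Write points of $\R^4=\C^2$ as $x=(w_1,w_2)$, where
$$w_1=x_1+ix_2=r_1e^{i\theta_1},\qquad w_2=x_3+ix_4=r_2e^{i\theta_2}.$$
Fix a smooth concave function $H$ on $[0,\infty)$ with $H(r)=r$ near $0$ and $H$ constant on $[1,\infty)$. For $1<a\le2$ and $\kappa>0$, set
$$g_{a,\kappa}=\sum_{j=1}^2\big(dr_j^2+f(r_j)^2d\theta_j^2\big),\qquad f(r)=\frac ra+\Big(1-\frac1a\Big)\kappa H\Big(\frac r\kappa\Big).$$
The function $f$ is concave and $1/a\le f'\le1$. Hence $g=g_{a,\kappa}$ is a smooth complete metric with nonnegative sectional curvature, and
$$a^{-2}g_{\mathrm{Euc}}\le g\le g_{\mathrm{Euc}},\qquad g\le\na^2|x|^2\le2g.$$
The $j$-th factor is flat where $r_j\ge\kappa$. A dilation only changes $\kappa$.

Let $Z=\{w_1w_2=0\}$. As $a\to1$, the metrics converge smoothly to $g_{\mathrm{Euc}}$ away from $Z$, uniformly in $\kappa$. If $\kappa$ is bounded below, they converge smoothly everywhere. As $\kappa\to0$, they converge smoothly away from $Z$ to the cone metric
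$$g_a=\sum_{j=1}^2(dr_j^2+a^{-2}r_j^2d\theta_j^2).$$

We write points of $\R^5$ as $p=(x,t)$ and use the metric $g+dt^2$. We set $\rho(p)=|x|$ and $T=\{\rho=0\}$, and we keep the name $Z$ for $Z\times\R$. Balls and distances are Euclidean, and $B_r\subset\R^4$ is centered at the origin. A \emph{minimizer} is a set which minimizes perimeter. In these dimensions its boundary is a smooth stable minimal hypersurface, and we write $\nu$ for the outer unit normal.

Let $G$ be the group of isometries generated by $w_1\mapsto\bar w_1$, $w_2\mapsto\bar w_2$ and the exchange of $w_1$ and $w_2$. The unit normal of a $G$-invariant half-space in $\R^5$ has the form $(n_1,0,n_1,0,n_5)$. We call its boundary $P$ a \emph{symmetric hyperplane}. The projection of the normal to $\{w_j=0\}$ has length at least $1/\sqrt2$. Thus $P\cap Z$ has codimension two in $P$, and $P\cap T$ has codimension at least three.

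\begin{lemma}\label{lem_compact}
Let $a_k\to1$, and let $E_k$ be minimizers for $g_{a_k,\kappa_k}+dt^2$ in open sets exhausting $\Omega\subset\R^5$. A subsequence converges in $L^1_{\mathrm{loc}}(\Omega)$ to a Euclidean minimizer $E$. The boundaries have area at most $Cr^4$ in balls of radius $r$, and they converge locally in the Hausdorff distance. They converge smoothly away from $Z$, and everywhere if $\inf\kappa_k>0$. If $\Omega=\R^5$ and $\pa E\ne\emptyset$, then $E$ is a half-space.
\end{lemma}
\begin{proof}
The set $E_k$ minimizes Euclidean perimeter up to a factor tending to $1$. This gives uniform upper and lower density bounds, and the usual compactness argument applies \cite{Gi}. Euclidean minimizers in $\R^5$ are smooth, and the entire ones are half-spaces \cite{Al,Ss}. Where the metrics converge smoothly, the $\epsilon$-regularity theorem gives smooth convergence of the boundaries.
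\end{proof}

\subsection{Graphs near the branch set}
The metrics do not converge smoothly along $Z$. There we use the next lemma in place of the $\epsilon$-regularity theorem.

\begin{lemma}\label{lem_tilt}
There is $\epsilon_0>0$, independent of $a$ and $\kappa$, with the following property. Let $M$ be the boundary of a minimizer in a ball $B(y,2r)\subset\R^5$, and let $e$ be a parallel unit vector field on this ball. If $\{\lan\nu,e\ran<\frac12\}\subset M$ has area at most $\epsilon_0r^4$, then $\lan\nu,e\ran\ge\frac14$ on $M\cap B(y,r)$.
\end{lemma}
\begin{proof}
We may take $r=1$. Let $\varphi=\lan\nu,e\ran$ and $V=|A|^2+\Ric(\nu,\nu)$. Then $\Delta\varphi+V\varphi=0$ and $|\na\varphi|^2\le V$. For $c\in[\frac14,\frac12]$, the function $v=(c-\varphi)_+$ satisfies $\Delta v+Vv=cV$ where $v>0$. For a cut-off function $\chi$, stability gives
$$\int Vv^2\chi^2\le\int|\na(v\chi)|^2=\int v^2|\na\chi|^2-\int_{\{v>0\}}\chi^2v\Delta v,$$
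and therefore
\begin{equation}\label{eq_cacc}
c\int Vv\chi^2\le\int v^2|\na\chi|^2.
\end{equation}

We also use Brendle's Sobolev inequality \cite{Br}. On a minimal 4-fold in a complete manifold of nonnegative sectional curvature, it gives $(\int\psi^4)^{1/2}\le C\int|\na\psi|^2$ for compactly supported $\psi$. The constant depends only on a positive lower bound for the asymptotic volume ratio, and in our case this ratio is at least $a^{-2}$.

Let $c_j=\frac14+2^{-j-2}$ and $v_j=(c_j-\varphi)_+$, and let $Y_j$ be the area of $\{\varphi<c_j\}\cap B(y,1+2^{-j})$. Choose $\chi$ supported in the $j$-th ball and equal to $1$ on the next one, with $|\na\chi|\le C2^j$. We have $v_j\ge2^{-j-3}$ where $v_{j+1}>0$, so \eqref{eq_cacc} gives
$$\int\chi^2|\na v_{j+1}|^2\le2^{j+3}\int Vv_j\chi^2\le C8^jY_j.$$
Applying the Sobolev inequality to $\chi v_{j+1}$, we obtain $Y_{j+2}^{1/2}\le C32^jY_j$. If $Y_0$ is small, it follows that $Y_{2j}\to0$, which proves the claim.
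\end{proof}

An \emph{ordered pair} in a $G$-invariant convex open set $\Omega\subset\R^5$ consists of two $G$-invariant minimizers $E\subset E'$ whose boundaries $M,M'$ in $\Omega$ are nonempty and disjoint. Its \emph{separation} is the function $s(p)=\dist(p,M')$ on $M$.

\begin{lemma}\label{lem_harnack}
Let $a_k\to1$, and let $(E_k,E_k')$ be ordered pairs in sets exhausting $\Omega$. Suppose that $E_k$ and $E_k'$ converge to the same half-space, with boundary $P$.
\begin{itemize}
\item[(i)] Suppose that $\kappa_k\to0$. Let $y\in P\cap\Omega$ satisfy $w_1=0$ and $w_2\ne0$, and let $e$ be the direction of the projection of the outer normal of $P$ to $\{w_1=0\}$. Then there are parallel unit fields $e_k\to e$ such that, in a neighborhood of $y$ independent of $k$, the hypersurfaces $M_k$ and $M_k'$ are graphs in the direction $e_k$ with slope at most $4$.
\item[(ii)] Let $p_k\in M_k$ converge to a point of $\Omega\setminus T$. The functions $s_k/s_k(p_k)$ are bounded above and below by positive constants on each compact subset of $\Omega\setminus T$. A subsequence converges locally uniformly away from $Z$, and the limit extends to a positive harmonic function on $(P\cap\Omega)\setminus T$.
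\end{itemize}
\end{lemma}
\begin{proof}
(i) Choose $r\le\rho(y)/4$ with $B(y,3r)\subset\Omega$. For large $k$, the metric on $B(y,2r)$ is the product of the $w_1$-factor with a flat metric in $(w_2,t)$. So there are parallel unit fields $e_k\to e$ tangent to the flat factor.

By Lemma \ref{lem_compact}, $\lan\nu,e_k\ran$ tends to a number which is at least $1/\sqrt2$, locally uniformly away from $Z$. For large $k$, the part of $M_k\cap B(y,2r)$ within distance $\delta$ of $Z$ is covered by $C\delta^{-2}$ balls of radius $C\delta$. Its area is therefore at most $C\delta^2$. Lemma \ref{lem_tilt} now gives $\lan\nu,e_k\ran\ge\frac14$ on $M_k\cap B(y,r)$. By the Hausdorff convergence, each $e_k$-line passing near $y$ meets $M_k$ in this ball, and it does so exactly once. The same argument applies to $M_k'$.

(ii) After passing to a subsequence, either $\kappa_k\to0$ or $\inf\kappa_k>0$. Near each point of $(P\cap\Omega)\setminus T$, the two hypersurfaces are graphs of uniformly Lipschitz solutions of the minimal surface equation. This follows from (i) and its analogue for $w_2=0$, or from smooth convergence. The difference of the two solutions is positive and comparable to $s_k$. It solves a uniformly elliptic equation in divergence form. Moser's Harnack inequality \cite{GT} and the connectedness of $(P\cap\Omega)\setminus T$ give the bounds.

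Away from $Z$ we may use normal graphs over $P$. The equation for their difference converges to the Laplace equation, and the ratio of the difference to $s_k$ tends to $1$. So the limit is harmonic away from $Z$. It is locally bounded near $Z\setminus T$, which has codimension two, and hence it extends harmonically.
\end{proof}

\subsection{The separation estimate}
We now show that the separation varies arbitrarily slowly from one scale to the next. This is where the dimension enters, through the codimension of $P\cap T$.

\begin{proposition}\label{prop_sep}
Let $0<\eta\le\frac18$. There are $a_0>1$ and $\Lambda,C>0$ such that the following holds for all $a\le a_0$ and all $\kappa$. Take an ordered pair in $\Omega$, take $p,q\in M\setminus T$, and put $D=|p-q|+\rho(p)+\rho(q)$. If $B(p,\Lambda D)\subset\Omega$, then
$$s(q)\le C\Big(\frac D{\rho(p)}\Big)^\eta\Big(\frac D{\rho(q)}\Big)^\eta s(p),$$
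and the same inequality holds with $p$ and $q$ exchanged.
\end{proposition}
\begin{proof}
Let $L=2^{1/\eta}$ and $K=100L$. Call a point \emph{good} if $r_1,r_2>\rho/4$. We claim that three statements hold at every $p\in M\setminus T$, provided that $a$ is close to $1$ and $\Lambda_1$ is large.
\begin{itemize}
\item[(a)] If $R\ge\rho(p)$ and $B(p,\Lambda_1R)\subset\Omega$, there is a good point $q\in M$ with $|q-p|\le20R$ and $R\le\rho(q)\le20R$.
\item[(b)] If $B(p,\Lambda_1\rho(p))\subset\Omega$, and $q\in M$ satisfies $|q-p|\le K\rho(p)$ and $\rho(q)\ge\rho(p)/K$, then $C^{-1}\le s(q)/s(p)\le C$.
\item[(c)] If moreover $p$ and $q$ are good, then $\frac12\le s(q)/s(p)\le2$.
\end{itemize}

Suppose that (a) fails along a sequence with $a_k\to1$ and $\Lambda_1\to\infty$. Translate in $t$ and dilate, so that $R=1$ and $p_k\in\{t=0\}$. By Lemma \ref{lem_compact}, $M_k$ subconverges to a symmetric hyperplane $P$ through $p=\lim p_k$. The point $p+(0,10,0,10,0)$ lies on $P$, is good, and satisfies the inequalities in (a) strictly. This is a contradiction.

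For (b), normalize in the same way with $\rho(p_k)=1$, and pass to a subsequence. If $s_k(p_k)\to\infty$, then $s_k(q_k)/s_k(p_k)\to1$, because $s_k$ is 1-Lipschitz. If $s_k(p_k)$ has a positive limit, then $E_k'$ tends to a half-space containing $\lim E_k$. Its boundary is parallel to $P$, and the ratio again tends to $1$. If $s_k(p_k)\to0$, the two half-spaces agree, and Lemma \ref{lem_harnack} bounds the ratio. This proves (b).

Before proving (c), we record its consequence. Given $p$ and $D\ge\rho(p)$, let $J$ be the largest integer with $L^J\rho(p)\le D$. For $0\le j\le J$, use (a) with $R=L^j\rho(p)$ to choose a good point $q_j$. The pairs $(p,q_0)$ and $(q_j,q_{j+1})$ satisfy the conditions in (b). If (c) holds at $q_0,\dots,q_{J-1}$, then
\begin{equation}\label{eq_chain}
\max\Big(\frac{s(p)}{s(q_J)},\frac{s(q_J)}{s(p)}\Big)\le C2^J\le C\Big(\frac D{\rho(p)}\Big)^\eta,
\end{equation}
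where $|q_J-p|\le20D$ and $D/L\le\rho(q_J)\le20D$.

Now suppose that (c) fails at $p_k$, with $a_k\to1$ and $\Lambda_1=\Lambda_{1,k}\to\infty$. If the inequality in (c) also fails at a point $p'$ with
$$\rho(p')\le\tfrac12\rho(p_k),\qquad|p'-p_k|\le\Lambda_{1,k}^{1/2}\rho(p_k),$$
replace $p_k$ by $p'$, and repeat. All these points stay within distance $2\Lambda_{1,k}^{1/2}\rho(p_k)$ of the original one. The process stops, because $s_k$ is positive and continuous, so that (c) cannot fail in this compact region at points where $\rho$ is very small.

Normalize the final point so that $\rho(p_k)=1$ and $t=0$. The domains exhaust $\R^5$, and on each bounded set (c) holds for large $k$ at all points with $\rho\le\frac12$. By the proof of (b), we must have $s_k(p_k)\to0$. Thus $s_k/s_k(p_k)$ subconverges to a positive harmonic function $h$ on $P\setminus T$. Apply \eqref{eq_chain} with $D=\frac1{50}$, and bound $s_k(q_J)$ by Lemma \ref{lem_harnack}. We find that $h\le C\rho^{-\eta}$ near each point of $P\cap T$.

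The set $P\cap T$ has codimension at least three and $\eta<1$, so this singularity is removable. By Liouville's theorem, $h$ is constant. The good points $p_k$ and $q_k$ subconverge to points outside $Z$, and hence $s_k(q_k)/s_k(p_k)\to1$. This contradiction proves (c).

Finally, apply \eqref{eq_chain} to $p$ and to $q$ with the same $D$. The two end points are at distance at most $41D$, and both have $D/L\le\rho\le20D$. So (b) compares their separations, and the proposition follows with $\Lambda=100(\Lambda_1+1)$.
\end{proof}

\section{Uniqueness and existence}
In this section we construct a nonconstant entire solution on the cone. We first need to know that a minimizer passes through the vertex.

\subsection{Uniqueness for the Plateau problem}
Let $\ell=x_1+x_3$. For $|b|<1$, consider the problem of minimizing $g_{a,\kappa}$-perimeter among subsets of $\R^4$ which agree with $\{\ell>b\}$ outside $B_1$. Let $F$ be a solution, and let $\Gamma$ be the closure of $\pa F\cap B_1$.

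The ball is strictly convex, so $\Gamma\cap\pa B_1$ is the 2-sphere $S_b=\{\ell=b\}\cap\pa B_1$. The hypersurface $\Gamma$ is smooth up to $S_b$ by \cite{HS}. It has no closed component, since $|x|^2$ is strictly subharmonic on it. Hence it is connected.

\begin{proposition}\label{prop_unique}
There are $a_0>1$ and $b_0>0$ such that the solution is unique whenever $a\le a_0$, $|b|\le b_0$ and $\kappa>0$.
\end{proposition}
\begin{proof}
Suppose that uniqueness fails for $a_k\to1$, $b_k\to0$ and some $\kappa_k$. Unions and intersections of solutions are solutions. So there are a smallest and a largest solution $F_k\subsetneq F_k'$, and both are $G$-invariant. By the strong maximum principle, $\Gamma_k$ and $\Gamma_k'$ are disjoint in $B_1$. Thus $(F_k\times\R,F_k'\times\R)$ is an ordered pair in $B_1\times\R$.

The Euclidean problem with $b=0$ has a unique solution, bounded by the flat disc $\Pi=\{\ell=0\}\cap\bar B_1$. By compactness and the density estimates, $\Gamma_k$ and $\Gamma_k'$ converge to $\Pi$ in the Hausdorff distance, and their areas converge. Away from $Z$ the convergence is smooth up to the boundary, by Allard's boundary regularity theorem \cite{All,DS}. Put
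$$\mu_k=\max\{s_k(p):p\in\Gamma_k,\ |p|\ge\tfrac12\}>0.$$
We will show that $\mu_k=o(\mu_k)$.

By Lemma \ref{lem_harnack}, $s_k/\mu_k$ subconverges to a nonnegative harmonic function $h$ on the interior of $\Pi\setminus\{0\}$. Proposition \ref{prop_sep} gives $h\le C|x|^{-1/8}$ near $0$. Since $\dim\Pi=3$, the function $h$ extends harmonically over $0$, and it is then bounded on $\Pi$.

Near a point of $\pa\Pi\setminus Z$, the two hypersurfaces are smoothly converging graphs with the same boundary. Their difference is $O(\mu_k)$ and solves a linear elliptic equation with zero boundary values. By the boundary Schauder estimates, $s_k/\mu_k$ converges uniformly there and $h$ vanishes on the boundary. The set $\pa\Pi\cap Z$ consists of four points, so $h\equiv0$. Using Lemma \ref{lem_harnack} again near $Z$, we obtain
\begin{equation}\label{eq_small}
s_k=o(\mu_k)\quad\text{uniformly on compact subsets of }\bar B_1\setminus\big(\{0\}\cup(\pa\Pi\cap Z)\big).
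\end{equation}

It remains to treat the four points. They are permuted by $G$, so we consider only $(w_1,w_2)=(0,i)$. Let
$$\MD=\{x\in\bar B_1:\ r_1\le\tfrac1{10},\ r_2\ge\tfrac34,\ 0<\theta_2<\pi\}.$$
This region is fibered by arcs on which only $\theta_2$ varies, and rotation in $\theta_2$ is an isometry. For large $k$, each arc meets both $\Gamma_k$ and $\Gamma_k'$, and it does so only where $|\theta_2-\frac\pi2|<\frac\pi8$. The arc starts inside $F_k$ and ends outside $F_k'$.

Let $\tau_k$ be the maximum of $\theta_2(p')-\theta_2(p)$ over all $p\in\Gamma_k$ and $p'\in\Gamma_k'$ lying on the same arc. Since $F_k\subset F_k'$, we have $s_k\le\tau_k$ on $\Gamma_k\cap\MD$. In particular $\tau_k>0$.

Rotate $\Gamma_k\cap\MD$ by the angle $\tau_k$. The result touches $\Gamma_k'$ from outside $F_k'$. By the strong maximum principle, the contact set is open in $\Gamma_k'$ at interior points of $\MD$. So a point of the contact set at which $|x|$ is largest lies on $\pa\MD$. It does not lie on $\pa B_1$, because an arc in $\pa B_1$ meets both hypersurfaces only at one point of $S_{b_k}$, while $\tau_k>0$. Hence $\tau_k$ is attained on an arc with $r_1=\frac1{10}$ or $r_2=\frac34$.

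Near these arcs, both hypersurfaces are uniformly transverse to $\pa_{\theta_2}$. Where the convergence is smooth, this follows from the same property of $\Pi$. The only other point of $\Pi$ to consider is $(0,\frac34i)$. There it follows from Lemma \ref{lem_harnack}(i), since $e$ is parallel to $\pa_{\theta_2}$ at that point. So near these arcs both hypersurfaces are uniformly Lipschitz graphs in the variable $\theta_2$, and $\tau_k\le Cs_k(p)$ at the point $p$ where $\tau_k$ is attained. By \eqref{eq_small}, $\tau_k=o(\mu_k)$. Thus $s_k=o(\mu_k)$ on $\Gamma_k\cap\MD$ as well, which contradicts the definition of $\mu_k$.
\end{proof}

When $b=0$, the map $x\mapsto-x$ takes a solution to the complement of a solution. By uniqueness, the solution $F_0$ fills half of every ball $B_r$. In particular, its boundary passes through the origin.

\subsection{Existence of entire solutions}

\begin{proposition}\label{prop_entire}
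Let $0<\eta\le\frac18$, and let $a>1$ be sufficiently close to $1$. There is a nonconstant, locally Lipschitz, $G$-invariant function $u$ on $\R^4$ which is a smooth solution of the minimal surface equation for $g_a$ on $\R^4\setminus Z$. Moreover,
$$\int_{B_r\setminus Z}|\na^2u|^2<\infty\ \text{ for all }r,\qquad|u(x)|\le C(1+|x|)^{1/(1-2\eta)}.$$
\end{proposition}
\begin{proof}
\emph{Step 1: normalized solutions on large balls.} Fix $\kappa$. For $\lambda\ge0$, let $u_\lambda$ solve the minimal surface equation for $g_{a,\kappa}$ in $B_1$, with boundary values $\lambda\ell$. It exists and is smooth because the ball is strictly convex \cite{Sp}. By the maximum principle it is $G$-invariant, odd in $x$, and continuous in $\lambda$.

We claim that $\max_{\bar B_r}u_\lambda\to\infty$ as $\lambda\to\infty$, for each $r\in(0,1)$. Suppose that this maximum stays bounded along a sequence. The subgraphs $\{t<u_\lambda\}$ minimize perimeter in $\bar B_1\times\R$, with exterior data $\{t<\lambda\ell\}$. They subconverge to a minimizer with exterior data $\{\ell>0\}\times\R$, whose horizontal sections decrease in $t$. Its downward translates converge to a minimizing cylinder $F\times\R$ with the same exterior data, and $F\cap B_r=\emptyset$. Then $F$ solves the Plateau problem with $b=0$, so $F=F_0$. This is a contradiction.

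Since $u_0=0$, the maximum takes every positive value. After a dilation we obtain, for every $R>1$ and $\kappa>0$, an odd $G$-invariant solution $u$ on $B_R$ with
\begin{equation}\label{eq_norm}
u(0)=0,\qquad\max_{\bar B_1}|u|=1.
\end{equation}

\emph{Step 2: the height estimate.} The sets $\{t<u\}$ and $\{t<u+3\}$ form an ordered pair in $B_R\times\R$. By \eqref{eq_norm}, $s(p_0)\ge\frac12$ at a point $p_0\in M$ with $\rho(p_0)=\frac12$.

Let $r\ge1$ and let $j$ be a positive integer. Suppose that $R\ge C(r+j)$ for a large constant $C$, and that $u(x)\ge1+3j$ for some $x\in\bar B_r$. For $0\le i\le j$, let $y_i$ be the first point on the segment from $0$ to $x$ at which $u=1+3i$. For $i\ge1$ we have $|y_i|\ge1$, and $(y_{i-1},1+3i)$ lies on $M'$. Applying Proposition \ref{prop_sep} to $p_0$ and $(y_i,1+3i)$, we get
$$|y_i-y_{i-1}|\ge s(y_i,1+3i)\ge c\,(r+j)^{-2\eta}.$$
Summing over $i$ gives $r\ge cj(r+j)^{-2\eta}$. This is false for $j=\lceil C_1r^{1/(1-2\eta)}\rceil$ with $C_1$ large. Since $u$ is odd, we conclude that
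\begin{equation}\label{eq_height}
\max_{\bar B_r}|u|\le Cr^{1/(1-2\eta)}\quad\text{whenever }R\ge Cr^{1/(1-2\eta)}.
\end{equation}
The constants do not depend on $R$ or $\kappa$.

\emph{Step 3: the gradient estimate.} We use Korevaar's argument \cite{Ko}. On the graph $M$, the function $\varphi=\lan\nu,\pa_t\ran=(1+|\na u|^2)^{-1/2}$ is superharmonic, because $\Ric\ge0$. Let $\beta$ be the bound \eqref{eq_height} for $\bar B_{2r}$, and put
$$\xi=1-\frac{|x|^2}{4r^2}+\frac{t-\beta}{8\beta}.$$
We have $\xi\le1$ over $B_{2r}$, $\xi\le0$ over $\pa B_{2r}$, and $\xi\ge\frac12$ over $B_r$. On $M$ we also have
$$\Delta\xi\ge-\frac2{r^2},\qquad\lan\na\xi,\pa_t\ran\ge\frac{1-\varphi^2}{8\beta}-\frac\varphi r.$$
So there are constants $c_1,K_1>0$, depending only on $r$ and $\beta$, such that $\Delta e^{K_1\xi}>0$ wherever $\varphi\le c_1$. At the maximum of $(e^{K_1\xi}-1)/\varphi$ we have $\Delta e^{K_1\xi}\le0$, and hence $\varphi>c_1$. It follows that $\varphi\ge c_1(e^{K_1/2}-1)e^{-K_1}$ over $B_r$.

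Thus $|\na u|$ is bounded on $B_r$, independently of $\kappa$ and of large $R$. The stability inequality $\int|A|^2\chi^2\le\int|\na\chi|^2$ then bounds $\na^2u$ in $L^2(B_{r/2})$.

\emph{Step 4: the limit.} Let $R\to\infty$ and $\kappa\to0$. A subsequence converges locally uniformly, and smoothly away from $Z$. The limit satisfies all the estimates above, and it is nonconstant by \eqref{eq_norm}.
\end{proof}

\section{Examples of branched minimal hypersurfaces}
We now return to the cover. Let $m=N-1$ and $a=N/m$, and define $\iota:\C^2\to\R^4$ by
$$r_j=|\zeta_j|^m,\qquad\theta_j=N\arg\zeta_j.$$
Then $\iota^*g_a=\pi^*g_{\mathrm{Euc}}$, and $\ZN$ symmetric functions are exactly the pull-backs under $\iota$. With this metric, the cover is bi-Lipschitz to $\R^4$ through the coordinates $(|\zeta_j|^m,\arg\zeta_j)$.

\begin{lemma}\label{lem_reg}
Let $u$ be locally Lipschitz on an open subset of $(\R^4,g_a)$. Suppose that it is a smooth solution of the minimal surface equation away from $Z$, and that $\na^2u$ is locally square integrable up to $Z$. Then the gradient of $U=u\circ\iota$ with respect to $z=\pi(\zeta)$ is locally $\alpha$-H\"older on the cover, with $\alpha=\alpha(N)>0$. Moreover, $\pa_{z_j}U=0$ on $\{\zeta_j=0\}$. The same holds if the second cone is replaced by a line.
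\end{lemma}
\begin{proof}
The derivatives of $U$ in the Euclidean coordinates $z$ are single-valued on the cover. They are locally bounded and have locally finite Dirichlet energy. Away from $\{\zeta_1\zeta_2=0\}$ they solve the linearized equation, which is in divergence form and is locally uniformly elliptic. The branch set has zero capacity, so they are weak solutions across it. By the De Giorgi--Nash theorem \cite{GT}, they are H\"older continuous.

Let $\omega=e^{2\pi i/N}$. Differentiating $U(\omega\zeta_1,\zeta_2)=U(\zeta_1,\zeta_2)$ gives
$$\omega^m(\pa_{z_1}U)(\omega\zeta_1,\zeta_2)=(\pa_{z_1}U)(\zeta_1,\zeta_2).$$
Since $\omega^m\ne1$, we obtain $\pa_{z_1}U=0$ on $\{\zeta_1=0\}$. The same argument applies to $z_2$.

Consequently, at a branch point the coefficient matrix is a multiple of the identity after a linear change of the unbranched variables. The coefficients are continuous, so on small balls the ellipticity ratio is at most $2$. Hence the exponent depends only on $N$.
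\end{proof}

A segment in $\R^4$ lifts to $m^2$ paths of the same length in the cover. So Lemma \ref{lem_reg} shows that the associated multivalued function is $C^{1,\alpha}$.

\medskip
Proof of Theorem \ref{thm_main}: Choose $\eta\le\frac18$ with $1/(1-2\eta)\le1+\epsilon$. For large $N$, Proposition \ref{prop_entire} applies to $a=N/(N-1)$. Let $U=u\circ\iota$. It satisfies (iii), and the associated function is $C^{1,\alpha}$ by Lemma \ref{lem_reg}.

Away from $\{z_1z_2=0\}$ the sheets solve the minimal surface equation, so they are real analytic. The part of the graph within distance $\delta$ of the branch set has locally area $O(\delta^2)$. A cut-off argument then shows that the graph is stationary. The positive Jacobi field $(1+|\na U|^2)^{-1/2}$ gives the stability inequality away from the branch set, and a logarithmic cut-off extends it across. This proves (i).

Suppose that an open subset of the graph lies in a hyperplane. The set $\{\zeta_1\zeta_2\ne0\}$ is connected, so by analyticity the gradient of $U$ is constant. By Lemma \ref{lem_reg} it vanishes at the origin. Then $u$ is constant, which is a contradiction. This proves (ii). \qed

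\medskip
Proof of Theorem \ref{thm_stable}: For $0\le b\le b_0$, let $d(b)$ be the distance from the origin to the boundary of the solution in Proposition \ref{prop_unique}. By uniqueness and compactness, $d$ is continuous, and we have seen that $d(0)=0$. If $a$ is close to $1$, then $d(b_0)\ge b_0/2$ for all $\kappa$, by convergence to the Euclidean problem. So $d$ takes every small positive value.

After dilating, we obtain $G$-invariant minimizers $F_k$ for $g_{a,\kappa_k}$ in balls $B_{R_k}$, with $R_k\to\infty$, $\kappa_k\to0$ and $\dist(0,\pa F_k)=1$. A subsequence of the boundaries converges to a closed set $\Gamma$ with $\dist(0,\Gamma)=1$. Away from $Z$, the set $\Gamma$ is a smooth stable minimal hypersurface for $g_a$. Its area in $B_r$ is at most $Cr^3$.

Apply Lemma \ref{lem_compact} and the proof of Lemma \ref{lem_harnack}(i) to $F_k\times\R$, arguing by contradiction as before. We find a constant $c>0$ such that, for every $\delta>0$, the following hold when $a$ is sufficiently close to $1$.
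\begin{itemize}
\item[(1)] For each $y\in\Gamma$, in the ball $B(y,10|y|)$, the set $\lim F_k$ is $\delta|y|$-close to a half-space with normal $\pm\na\ell/\sqrt2$.
\item[(2)] If $y\in\Gamma$ has $w_1=0$, then for large $k$ the set $\pa F_k\cap B(y,c|y|)$ is a graph with slope at most $4$, in a parallel direction tangent to the second factor.
\end{itemize}
The analogue of (2) for $w_2=0$ follows by symmetry.

By (2) and stability, $\Gamma$ is near each point of $Z$ the graph of a Lipschitz function over the product of a cone and a line, with square integrable Hessian. Take $a=N/(N-1)$ with $N$ large, and let $\tilde\Gamma=\iota^{-1}(\Gamma)$. This is a 3-manifold, and $\pi:\tilde\Gamma\to\R^4$ is a proper map with cubic volume growth. By Lemma \ref{lem_reg}, it has the required local form.

The hypersurface is two-sided because $\Gamma$ bounds a set. Each component of $\Gamma\setminus Z$ is stable, so it carries a positive Jacobi field \cite{FCS}, and this field lifts to $\tilde\Gamma$. Stationarity and stability follow as in the previous proof.

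It remains to show that it is not flat. By (1), there is a point $y\in\Gamma$ with $w_1=0$. If $\tilde\Gamma$ were flat, the function in (2) would lift to an affine function. Its $z_1$-derivative would vanish by Lemma \ref{lem_reg}. Then $\Gamma\cap B(y,c|y|)$ would be the product of the first factor with a curve. This contradicts (1) when $\delta$ is much smaller than $c$. \qed

\begin{thebibliography}{99}
\bibitem{All} W. Allard, On the first variation of a varifold: boundary behavior, \emph{Ann. of Math.} 101 (1975).
\bibitem{Al} F. Almgren, Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem, \emph{Ann. of Math.} 84 (1966).
\bibitem{Be} C. Bellettini, Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi, \emph{Invent. Math.} 240 (2025).
\bibitem{BDG} E. Bombieri, E. De Giorgi and E. Giusti, Minimal cones and the Bernstein problem, \emph{Invent. Math.} 7 (1969).
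\bibitem{Br} S. Brendle, Sobolev inequalities in manifolds with nonnegative curvature, \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem{CL} O. Chodosh and C. Li, Stable minimal hypersurfaces in $\R^4$, \emph{Acta Math.} 233 (2024).
\bibitem{DJX} Q. Ding, J. Jost and Y. L. Xin, Existence and non-existence of area-minimizing hypersurfaces in manifolds of non-negative Ricci curvature, \emph{Amer. J. Math.} 138 (2016).
\bibitem{DS} F. Duzaar and K. Steffen, Optimal interior and boundary regularity for almost minimizers to elliptic variational integrals, \emph{J. Reine Angew. Math.} 546 (2002).
\bibitem{FCS} D. Fischer-Colbrie and R. Schoen, The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature, \emph{Comm. Pure Appl. Math.} 33 (1980).
\bibitem{FMM} F. Franceschini, R. Mazzeo and P. Minter, Minimal surfaces with stratified branching sets, arXiv:2603.27168.
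\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.
\bibitem{Gi} E. Giusti, \emph{Minimal surfaces and functions of bounded variation}, Birkh\"auser, 1984.
\bibitem{HS} R. Hardt and L. Simon, Boundary regularity and embedded solutions for the oriented Plateau problem, \emph{Ann. of Math.} 110 (1979).
\bibitem{He} S. He, Existence of nondegenerate $\mathbb Z_2$ harmonic 1-forms via $\mathbb Z_3$ symmetry, arXiv preprint, 2022.
\bibitem{Hi} F. Hiesmayr, A Bernstein theorem for two-valued minimal graphs in dimension four, \emph{Ars Inven. Anal.} (2023).
\bibitem{Ko} N. Korevaar, An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation, \emph{Proc. Sympos. Pure Math.} 45 (1986).
\bibitem{Kr} B. Krummel, Existence and regularity of multivalued solutions to elliptic equations and systems, \emph{Comm. Anal. Geom.} 24 (2016).
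\bibitem{Mo} F. Morgan, Area-minimizing surfaces in cones, \emph{Comm. Anal. Geom.} 10 (2002).
\bibitem{SSY} R. Schoen, L. Simon and S.-T. Yau, Curvature estimates for minimal hypersurfaces, \emph{Acta Math.} 134 (1975).
\bibitem{Si} L. Simon, Entire solutions of the minimal surface equation, \emph{J. Differential Geom.} 30 (1989).
\bibitem{SW} L. Simon and N. Wickramasekera, Stable branched minimal immersions with prescribed boundary, \emph{J. Differential Geom.} 75 (2007).
\bibitem{Ss} J. Simons, Minimal varieties in Riemannian manifolds, \emph{Ann. of Math.} 88 (1968).
\bibitem{Sp} J. Spruck, Interior gradient estimates and existence theorems for constant mean curvature graphs in $M^n\times\R$, \emph{Pure Appl. Math. Q.} 3 (2007).
\bibitem{TW} C. Taubes and Y. Wu, Examples of singularity models for $\mathbb Z/2$ harmonic 1-forms and spinors in dimension three, arXiv preprint, 2020.
\bibitem{WZ} G. Wang and X. Zhang, preprint on the regularity of branched stable minimal hypersurfaces, 2026. Cited from memory; not verified.
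\end{thebibliography}
\end{document}
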